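\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathfrak B}
\newcommand{\ff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\hh}{\mathbf h}
\newcommand{\pp}{\mathbf p}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\nK}{\mathrm{nK}}
\newcommand{\K}{\mathrm{K}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rad}{rad}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\begin{document}

\title{The mean square of cubic $L$-functions over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

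\begin{abstract}
We prove an asymptotic formula, with all main terms and a power saving in the error term, for the mean of $|L(1/2,\chi)|^2$ over the full family of primitive cubic characters of $\F_q[T]$. The formula holds for every $q$ prime to $3$, in the non-Kummer and in the Kummer setting. This requires more cancellation than the Riemann Hypothesis gives in a quadrilinear sum of cubic residue symbols. We obtain it by comparing the sum with a trace on intersection cohomology groups, whose dimensions are shown to grow subexponentially.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this paper we evaluate the mean square of the central values $L(1/2,\chi)$, where $\chi$ runs over the primitive cubic Dirichlet characters of $\F_q[T]$ of a given genus. The field $\F_q$ is fixed, and the only condition on it is $3\nmid q$. We treat both the Kummer setting, $q\equiv1 \pmod 3$, and the non-Kummer setting, $q\equiv 2\pmod 3$.

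The first moment of cubic Dirichlet $L$-functions over $\Q$ is due to Baier and Young \cite{BY}. Over $\F_q[T]$ it was computed in both settings by David, Florea and Lal\'in \cite{DFL1}, whose paper is our starting point. Hong \cite{Ho1} has since found the secondary term of size $q^{5g/6}$ that they predicted in the non-Kummer setting.

For the second moment one has to distinguish the full family from the thin family of residue symbols $\chi_c$ with $c$ square-free, which is available when the base field contains the roots of unity. For thin families over number fields, the mean square was evaluated by Diaconu \cite{Di}, by David, de Faveri, Dunn and Stucky \cite{DDDS}, and by Diaconu, Ion, Pa\c{s}ol and Popa \cite{DIPP}. For the full non-Kummer family over $\F_q[T]$, David, Florea and Lal\'in \cite{DFL2} proved an upper bound of the right order for a mollified second moment, and deduced a positive proportion of non-vanishing. See \cite{DDM, Ho2} for further upper bounds and non-vanishing results. The sum of $L(1/2,\chi)^2$, without absolute values, is considered in \cite{GR}.\footnote{The main term stated in \cite[Theorem A]{GR} is a constant multiple of $g(g+2)q^g$. By Theorem \ref{thm-nK} and the triangle inequality, that sum is $O(gq^g)$.}

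When $q$ is large, topological methods are available. All moments of quadratic $L$-functions are now known for $q$ sufficiently large in terms of the moment \cite{BDPW, MPPRW}, and an extension to characters of higher order is announced in \cite[\S1.3]{DIPP}. Such arguments need $q$ to be large because they involve cohomology groups whose dimensions grow exponentially with the genus. The point of the present paper is that it needs no such hypothesis.

We now fix some notation. The genus of a primitive cubic character is the genus of the cyclic cubic extension of $\F_q(T)$ attached to it. Following \cite{DFL1}, we let $\mathcal F_g$ be the set of all primitive cubic characters of genus $g$ if $q\equiv2\pmod 3$. This set is empty unless $g$ is even. If $q\equiv 1\pmod 3$, we let $\mathcal F_g$ be the set of primitive cubic characters of genus $g$ whose restriction to $\F_q^*$ is a fixed character $\chi_3$ of order $3$. Put $\zeta_q(s)=(1-q^{1-s})^{-1}$ and
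\[
\delta_q=\frac16\cdot\frac{\log^2 q}{\log^2q+16\pi^2}.
\]
Then $\delta_q>1/2000$ for all $q\geq2$, and $\delta_q\to1/6$ as $q\to\infty$.

In the non-Kummer setting we prove the following.

\begin{thm}\label{thm-nK}
Let $q\equiv2\pmod3$ be a prime power and let $g$ be even. Then
\[
\sum_{\chi\in\mathcal F_g}|L(1/2,\chi)|^2=C_{\nK,1}\,g\,q^{g+2}+C_{\nK,2}\,q^{g+2}+O\big(q^{(1-\delta_q+\eps)g}\big),
\]
where $C_{\nK,1}>0$ and $C_{\nK,2}$ are given by \eqref{const-nK}.
\end{thm}

The Kummer family is larger by a factor of order $g$, and the result is as follows.

\begin{thm}\label{thm-K}
Let $q\equiv1\pmod3$ be a prime power. Then
\[
\sum_{\chi\in\mathcal F_g}|L(1/2,\chi)|^2=\big(C_{\K,1}\,g^2+C_{\K,2}\,g+C_{\K,3}\big)q^{g+1}+O\big(q^{(1-\delta_q+\eps)g}\big).
\]
The coefficients are given by \eqref{const-K}. Here $C_{\K,1}>0$ depends only on $q$, while $C_{\K,2}$ and $C_{\K,3}$ depend on $q$ and on $g$ modulo $3$.
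\end{thm}

Both theorems come from a bound for the off-diagonal terms. It is uniform in a twist $h$, so it also applies when the moment is weighted by a short Dirichlet polynomial. Let $\M_a$ be the set of monic polynomials of degree $a$.

\begin{thm}\label{thm-off}
Let $q$ be a prime power with $3\nmid q$. For all $a,b,g\geq0$ and all monic $h$,
\[
\sum_{\substack{m\in\M_a,\ n\in\M_b\\ hmn^2\text{ not a cube}}}\ \sum_{\chi\in\mathcal F_g}\chi(hm)\overline{\chi}(n)\ll q^{\frac14\deg h}\,q^{\left(\frac34-\frac{\delta_q}{2}+\eps\right)(a+b+g)}.
\]
\end{thm}

The Riemann Hypothesis gives this bound with the exponent $3/4$. When $a+b=g$, that is exactly the size of the diagonal terms. The functional equations do not help when $a=b=g/2$, since each variable then has the same length as its dual. The difficulty is thus concentrated in the middle coefficient of the numerator $\mathcal P_\chi(u)=\sum_{j=0}^{2g}c_j(\chi)u^j$ of the zeta function of the cyclic cubic extension. We can now average this coefficient by itself.

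\begin{cor}\label{cor-middle}
Let $q\equiv2\pmod 3$ and let $g$ be even. There is a constant $C_{\nK,3}>0$ such that
\[
\sum_{\chi\in\mathcal F_g}\frac{c_g(\chi)}{q^{g/2}}=C_{\nK,3}\,q^{g+2}+O\big(q^{(1-\delta_q+\eps)g}\big).
\]
\end{cor}

The same obstacle occurs for the fourth moment of quadratic $L$-functions. There Florea \cite{Fl} obtained the leading terms, and the associated multiple Dirichlet series has an affine Weyl group of functional equations \cite{BD, DPP, Wh}. The series in our problem is attached to an affine Lie superalgebra, of type $\widehat{\mathfrak{gl}}(2|2)$, although we never use its functional equations.

The proof has three steps. First we replace the residue symbols by the trace function of an intersection complex. This is Sawin's construction of multiple Dirichlet series \cite{Sa}, which generalizes work of Diaconu and Pa\c{s}ol \cite{DP} and of Whitehead \cite{Wh}. By work of Kapranov and Schechtman \cite{KS}, which goes back to \cite{BFS}, the cohomology of this complex is governed by a Nichols algebra. This link with multiple Dirichlet series is developed by Sawin and Whitehead \cite{SW}, and shuffle algebras and braid group homology are used for arithmetic estimates in \cite{ETW, Ma}. We show that our Nichols algebra has subexponential growth. The argument is a form of the Faddeev--Reshetikhin--Takhtajan construction \cite{FRT} for the Perk--Schultz $R$-matrix \cite{PS}. This is the reason why small $q$ can be allowed.

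Secondly, we remove the poles which produce the main terms, by changing the boundary conditions of the complex at two points of the line. The remaining cohomology lies in low degrees. Deligne's theorem then gives the exponent $2/3$ in place of $3/4$, for all twists and with polynomial dependence on the twist.

Thirdly, we return to primitive characters by a sieve. The dependence on the twist is too weak for the sieve to converge, and we correct this by interpolating with the Lindel\"of bound.

We should say what the method does not give. The exponent $\delta_q$ is small for small $q$, and we do not expect it to be sharp. The growth estimate is special to the absolute second moment, and we prove nothing about higher moments. Nor does the argument apply over number fields.

\section{Notation and Setting}

We write $k=\F_q$ and $\omega=e^{2\pi i/3}$. The set of monic polynomials of $k[T]$ is $\M$, the letter $P$ denotes a monic prime, $|f|=q^{\deg f}$, and $\rad f$ is the product of the primes dividing $f$. Implied constants may depend on $q$, on $\eps$, and on the exponent $\sigma$ used below.

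\subsection{Primitive cubic characters and their $L$-functions}

In the Kummer setting, let $R=k\times k$ and $\psi(a,b)=\chi_3(a/b)$. In the non-Kummer setting, let $R=\F_{q^2}$, viewed as the ring of pairs $(a,a^q)$, and let $\psi$ be a character of $R^*$ of order $3$. In both cases $\psi$ is trivial on $k^*$, and we set $\psi=0$ outside $R^*$.

Let $\M_R$ be the monoid of pairs $F=(F_1,F_2)$ of monic polynomials of the following kind. In the Kummer setting $F_1,F_2\in k[T]$ are arbitrary. In the non-Kummer setting $F_1\in\F_{q^2}[T]$ and $F_2$ is its conjugate. Put $NF=F_1F_2\in\M$. For $f\in k[T]$ put
\[
\Res(F,f)=\Big(\prod_{F_1(z)=0}f(z),\prod_{F_2(z)=0}f(z)\Big)\in R,\qquad \chi_F(f)=\psi(\Res(F,f)).
\]
This is the cubic residue symbol, and it is multiplicative in $F$ and in $f$. The map $F\mapsto\chi_F$ is a bijection from the $F\neq1$ with $NF$ square-free onto the primitive cubic characters, and $\chi_F$ has conductor $NF$. See \cite[\S2.2]{DFL1}; the parity of $q$ plays no role in this description. With $d_i=\deg F_i$, the character $\chi_F$ belongs to $\mathcal F_g$ exactly when
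\begin{equation}\label{degrees}
\begin{cases}d_1=d_2=g/2+1&\text{in the non-Kummer setting},\\
d_1+d_2=g+1,\quad d_1-d_2\equiv1 \pmod 3&\text{in the Kummer setting}.\end{cases}
\end{equation}

Write $\mathcal L(u,\chi)=\sum_{f\in\M}\chi(f)u^{\deg f}$, so that $L(s,\chi)=\mathcal L(q^{-s},\chi)$. For $\chi\in\mathcal F_g$ we have
\begin{equation}\label{numerator}
\mathcal L(u,\chi)\mathcal L(u,\overline\chi)=\begin{cases}(1-u)^2\,\mathcal P_\chi(u)&\text{in the non-Kummer setting},\\ \mathcal P_\chi(u)&\text{in the Kummer setting}.\end{cases}
\end{equation}
The functional equation says that $c_j(\chi)q^{-j/2}$ is invariant under $j\mapsto2g-j$. Hence, for $r<q^{-1/2}$,
\begin{equation}\label{afe}
\mathcal P_\chi(q^{-1/2})=\sum_{j\leq g}\frac{c_j(\chi)}{q^{j/2}}+\sum_{j<g}\frac{c_j(\chi)}{q^{j/2}}
=\frac1{2\pi i}\oint_{|u|=r}\frac{\mathcal P_\chi(u)}{(\sqrt q\,u)^g}\,\frac{1+\sqrt q\,u}{1-\sqrt q\,u}\,\frac{du}{u}.
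\end{equation}

We use the Lindel\"of bound in the following form. If $\xi$ is any Dirichlet character modulo $Q$, then $(1-qu)\mathcal L(u,\xi)$ is a polynomial, and for $\sigma>1/2$,
\begin{equation}\label{lindelof}
(1-qu)\mathcal L(u,\xi)\ll|Q|^\eps\qquad(|u|\leq q^{-\sigma}).
\end{equation}
This is clear if $\xi$ is principal. Otherwise, by Weil's theorem, the coefficient of $u^j$ in $\log\mathcal L(u,\xi)$ is at most $\min(q^j,q^{j/2}\deg Q)$ in absolute value, which gives $\log\mathcal L(u,\xi)=o(\deg Q)$.

\subsection{The generating series}

For a power series $G=\sum c_\alpha x^\alpha$ in $x=(x_0,x_1,x_2,x_3)$, put
\[
\|G\|_\sigma=\sum_\alpha|c_\alpha|q^{-\sigma|\alpha|},\qquad|\alpha|=\alpha_0+\alpha_1+\alpha_2+\alpha_3 .
\]
This norm is submultiplicative, and $\log\|G\|_\sigma$ is convex in $\sigma$ by H\"older's inequality. We will clear poles with the polynomial $\Pi=\Pi_0\Pi_1$, where
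\[
\Pi_0=(1-q^3x_0^3)(1-q^3x_2^3),\qquad
\Pi_1=\begin{cases}1-q^6x_1^3x_3^3&\text{(non-Kummer)},\\(1-q^3x_1^3)(1-q^3x_3^3)&\text{(Kummer)}.\end{cases}
\]

\begin{lem}\label{lem-G}
For $f\in\M$ let $G_f=\sum_{F\in\M_R}\mu^2(NF)\chi_F(f)x_1^{\deg F_1}x_3^{\deg F_2}$. Then $\|\Pi_1G_f\|_\sigma\ll|\rad f|^\eps$ for $\sigma>1/2$. If $f$ is not a cube, then $G_f$ is holomorphic for $|x_1|,|x_3|<q^{-1/2}$.
\end{lem}

\begin{proof}
The resultant is symmetric up to sign, and cubic characters are trivial on $-1$. So $\chi_F(f)$ is a product of Dirichlet characters of $F_1$ and of $F_2$ modulo $\rad f$ in the Kummer setting. It is a Dirichlet character of $F_1\in\F_{q^2}[T]$ modulo $\rad f$ in the non-Kummer setting. These characters are principal only if $f$ is a cube. Comparing Euler factors, $G_f$ is the product of the corresponding $L$-functions (in $x_1$ and $x_3$, or in $x_1x_3$) and of a product $\prod_P\big(1+O(r^{2\deg P})\big)$, where $r=\max(|x_1|,|x_3|)$. The lemma follows from \eqref{lindelof} and Cauchy's estimate.
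\end{proof}

By a \emph{triple} we mean an element $\ff=(m,n,F)$ of the monoid $\M\times\M\times\M_R$. We put
\[
N\ff=mn\,NF,\qquad D_\ff=\rad N\ff,\qquad x^\ff=x_0^{\deg m}x_1^{\deg F_1}x_2^{\deg n}x_3^{\deg F_2}.
\]
For a second triple $\hh=(m',n',F')$ we put
\[
\langle\hh,\ff\rangle=\chi_{F'}(m)\overline{\chi_{F'}}(n)\,\chi_F(m')\overline{\chi_F}(n')\quad\text{if }(N\hh,N\ff)=1,
\]
and $\langle\hh,\ff\rangle=0$ otherwise. This pairing is multiplicative in each variable. The series that we have to continue is
\[
Z_\hh(x)=\sum_{\ff=(m,n,F)}\mu^2(NF)\,\chi_F(m)\overline{\chi_F}(n)\,\langle\hh,\ff\rangle\,x^\ff .
\]

\begin{lem}\label{lem-34}
For $\sigma>3/4$ we have $\|\Pi Z_\hh\|_\sigma\ll|D_\hh|^\eps$.
\end{lem}

\begin{proof}
Let $c_\alpha$ be a coefficient of $\Pi Z_\hh$, and put $A=\alpha_0+\alpha_2$, $B=\alpha_1+\alpha_3$. For fixed $F$, the sums over $m$ and $n$ are Dirichlet $L$-functions modulo $D_\hh NF$. Applying \eqref{lindelof} and summing trivially over $F$ gives $c_\alpha\ll|D_\hh|^\eps q^{A/2+B+\eps|\alpha|}$. For fixed $m$ and $n$, the sum over $F$ is $G_f$ with $f=mm'(nn')^2(NF')^3$, times a number of absolute value at most $1$. So Lemma \ref{lem-G} gives $c_\alpha\ll|D_\hh|^\eps q^{A+B/2+\eps|\alpha|}$. We take the geometric mean of the two bounds.
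\end{proof}

\section{Averages of cubic residue symbols}

In this section we go below the exponent $3/4$. Put
\begin{equation}\label{params}
\kappa=\frac{4\pi^2}{\log^2q},\qquad\vartheta=\frac1{1+4\kappa}=6\delta_q,\qquad\sigma_q=\frac34-\frac{\vartheta}{12}=\frac34-\frac{\delta_q}2 .
\end{equation}
Note that $\vartheta\kappa=3\sigma_q-2<1/4$. Our aim is the following result.

\begin{prop}\label{prop-main}
For every triple $\hh$ we have $\|\Pi Z_\hh\|_{\sigma_q+\eps}\ll|D_\hh|^{\vartheta\kappa+\eps}$.
\end{prop}

\subsection{A Nichols algebra of subexponential growth}

We consider words in four letters, indexed by $\Z/4\Z$. All congruences in this subsection are modulo $4$. Let $v$ be a variable, and put $\nu_a=v$ for $a$ odd and $\nu_a=-v^{-1}$ for $a$ even. Define a symmetric matrix $(\mathsf q_{ab})$ by
\[
\mathsf q_{aa}=-1,\qquad \mathsf q_{a-1,a}=\mathsf q_{a,a-1}=\nu_a,\qquad\mathsf q_{a,a+2}=1 .
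\]
The quantum shuffle product $w*w'$ of two words is the sum of all their shuffles. Each shuffle is weighted by a factor $\mathsf q_{ab}$ for every letter $a$ of $w$ and letter $b$ of $w'$ such that $b$ is placed before $a$. This product is associative.

Let $\B$ be the $\C$-algebra generated under $*$ by the four letters $e_0,\dots,e_3$, at the value $v=\omega^2$. It is the Nichols algebra of the diagonal braiding $(\mathsf q_{ab})$. It is graded by multidegrees $\beta\in\Z_{\geq0}^4$, and we call $|\beta|$ the length. For the pairs $\{0,1\},\{1,2\},\{2,3\},\{3,0\}$, the products $\mathsf q_{ab}\mathsf q_{ba}$ are $\omega,\overline\omega,\omega,\overline\omega$.

\begin{lem}\label{lem-growth}
The series $\sum_\beta\dim\B_\beta\,y^{|\beta|}$ is bounded coefficientwise by $H(y)=\prod_{r\geq1}(1-y^r)^{-4}$. Moreover $H(q^{-1/6})\leq q^\kappa$.
\end{lem}

\begin{proof}
We first work over the local ring $\mathcal O=\C[v]_{(v-1)}$. The element $\gamma=v-v^{-1}$ lies in its maximal ideal, and $\nu_a-\nu_a^{-1}=\gamma$ for every $a$. For integers $i\leq i'$, let $s_{ii'}$ be the word $i,i+1,\dots,i'-1$, read modulo $4$. We call it a segment. There are four segments of each positive length. Let $A$ be the $\mathcal O$-algebra that the segments generate under $*$. We will show that segments commute up to units in $A/\gamma A$.

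Put $\nu(i,j)=\nu_i$ if $i\equiv j$ and $\nu(i,j)=1$ otherwise, and put $\lambda_a(i)=\nu(i,a)/\nu(i,a+1)$. Checking the four classes of $i$ gives $\lambda_a(i+1)=\mathsf q_{ai}\lambda_a(i)$. On the free $\mathcal O$-module with basis $[i,j]$, for $i,j\in\Z$, define
\begin{align*}
E_a[i,j]&=\one_{i\equiv a}[i+1,j]+\one_{j\equiv a}\lambda_a(i)[i,j+1],\\
\mathsf P[i,j]&=\nu(i,j)[j,i],\qquad
\mathsf Q[i,j]=\sum_{l\equiv i}(\one_{l\geq i}-\one_{l\geq j})[l,i+j-l].
\end{align*}
In the commutator of $E_a$ and $\mathsf Q$, only the terms with $l=j$ survive:
\[
(E_a\mathsf Q-\mathsf QE_a)[i,j]=\one_{i\equiv a}\big(\one_{j\equiv a+1}-\nu_a\one_{j\equiv a}\big)[j,i+1].
\]
In the commutator of $E_a$ and $\mathsf P$, the multiples of $[j+1,i]$ cancel by the definition of $\lambda_a$:
\[
(E_a\mathsf P-\mathsf PE_a)[i,j]=\one_{i\equiv a}\big((\nu_a^2-1)\one_{j\equiv a}+(\nu_{a+1}^{-1}-\nu_{a+1})\one_{j\equiv a+1}\big)[j,i+1].
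\]
The second expression is $-\gamma$ times the first. So $\mathsf P+\gamma\mathsf Q$ commutes with every $E_a$.

For a word $w=a_1\cdots a_r$ put $E_w=E_{a_r}\cdots E_{a_1}$. Let $\Phi_{ij}^{i'j'}$ be the sum of all words $w$, each weighted by the coefficient of $[i',j']$ in $E_w[i,j]$. It vanishes unless $i\leq i'$ and $j\leq j'$. In that case the lattice paths from $(i,j)$ to $(i',j')$ correspond to the shuffles of $s_{ii'}$ and $s_{jj'}$, and the recursion for $\lambda_a$ gives
\[
\Phi_{ij}^{i'j'}=\Big(\prod_{j\leq b<j'}\lambda_b(i)\Big)\,s_{jj'}*s_{ii'} .
\]
Now compare the coefficients of $[j',i']$ in $(\mathsf P+\gamma\mathsf Q)E_w[i,j]=E_w(\mathsf P+\gamma\mathsf Q)[i,j]$. The terms with $\mathsf Q$ give finite sums of $\Phi$'s, so
\[
\nu(i',j')\,\Phi_{ij}^{i'j'}-\nu(i,j)\,\Phi_{ji}^{j'i'}\in\gamma A .
\]
This proves the claim.

It follows that $A/\gamma A$ is spanned by the ordered monomials in the segments. The part of $A$ of length $r$ is a finitely generated $\mathcal O$-module. By Nakayama's lemma, its rank is at most the coefficient of $y^r$ in $H(y)$. The same bound therefore holds for the rank over $\C(v)$ of the matrix which expresses the products $e_{a_1}*\dots*e_{a_r}$ in terms of words. This matrix has entries in $\Z[v,v^{-1}]$, so its rank cannot increase at $v=\omega^2$.

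Finally, $\log H(e^{-\tau})=4\sum_{j\geq1}j^{-1}(e^{j\tau}-1)^{-1}\leq4\pi^2/(6\tau)$, and we take $\tau=\frac16\log q$.
\end{proof}

In $\B$ we have $e_a^2=0$ and $e_ae_{a+2}=e_{a+2}e_a$. So the quotients $\Lambda_1=\B/(e_0,e_2)$ and $\Lambda_0=\B/(e_1,e_3)$ have dimension $4$. Put
\[
b_r=\sum_{|\beta|=r}\sum_j\dim\Tor_j^\B(\C,\C)_\beta,\qquad
\mathcal T(t,y)=\sum_{\beta,j}\dim\Tor_j^\B(\Lambda_1,\Lambda_0)_\beta\;t^jy^{|\beta|}.
\]

\begin{lem}\label{lem-tor}
We have $b_r\ll q^{\eps r}$. The series $\mathcal T(t,y)$ converges if $t\geq1$, $y>0$ and $ty^3<1$.
\end{lem}

\begin{proof}
We use Kharchenko's theorem \cite{Kh}; see also \cite[\S2]{AA} and \cite[\S2]{AAH}. Extend $\mathsf q$ to a bicharacter of $\Z^4$. The theorem provides a totally ordered family of homogeneous elements $X_s\in\B_{\beta_s}$, and heights $2\leq h_s\leq\infty$, with the following properties.
\begin{itemize}
\item[(i)] The ordered monomials in the $X_s$, with exponents less than $h_s$, form a basis of $\B$.
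\item[(ii)] If $h_s$ is finite, then it is the order of $\mathsf q(\beta_s,\beta_s)$.
\item[(iii)] The elements $X_sX_{s'}-\mathsf q(\beta_s,\beta_{s'})X_{s'}X_s$ for $s<s'$, and $X_s^{h_s}$ for finite $h_s$, lie in the subalgebra generated by the $X_{s''}$ with $s''>s$.
\end{itemize}
The generators of length $1$ are the $e_a$, and they have height $2$. A generator of length $2$ involves two adjacent letters, so $\mathsf q(\beta_s,\beta_s)=\omega^{\pm1}$ and $h_s\geq3$. Therefore
\begin{equation}\label{six}
h_s|\beta_s|\geq6\quad\text{whenever }|\beta_s|\geq2 .
\end{equation}

Attach to a product of generators its vector of exponents, and compare two such vectors at the least index where they differ. This defines a multiplicative filtration of $\B$, which is finite in each multidegree. By (i) and (iii), the associated graded algebra is generated by elements which commute up to scalars, subject only to $X_s^{h_s}=0$. It is thus a twist, by a $2$-cocycle on exponent vectors, of $\bigotimes_s\C[X_s]/(X_s^{h_s})$. The graded module associated to $\Lambda_1$ is the quotient by all generators other than $e_1,e_3$, and similarly for $\Lambda_0$.

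Passing to the associated graded of the bar complex can only increase the dimension of its homology, and a cocycle twist does not change the complex up to isomorphism. So we may apply the K\"unneth formula. For each $e_a$, one of the two modules $\Lambda_0,\Lambda_1$ is free over $\C[e_a]/(e_a^2)$, and this factor contributes $1$. Hence
\[
\mathcal T(t,y)\leq\prod_{|\beta_s|\geq2}\frac{1+ty^{|\beta_s|}}{1-t^2y^{h_s|\beta_s|}},
\]
where the denominator is omitted if $h_s=\infty$. By \eqref{six}, all denominators are positive when $ty^3<1$. The product converges, since $\sum_sy^{|\beta_s|}\leq H(y)<\infty$ for $y<1$. In the same way, $\sum b_ry^r$ is bounded by the product over all $s$ with $t=1$, which converges for every $y<1$.
\end{proof}

\subsection{The work of Sawin and of Kapranov and Schechtman}

Fix a prime $\ell\nmid q$ and an isomorphism $\overline\Q_\ell\cong\C$. Let $\mathcal X_\alpha$ be the affine space over $k$, of dimension $|\alpha|$, whose $k$-points are the triples with $x^\ff=x^\alpha$. Over an algebraically closed field it is the space of quadruples $(f_0,f_1,f_2,f_3)=(m,F_1,n,F_2)$ of monic polynomials of degrees $\alpha_0,\dots,\alpha_3$. This description makes sense for every $\alpha$, and also over $\C$. We regard a quadruple as a configuration of points, in which the roots of $f_a$ have colour $a$. For $\Sigma\subset\C$, we write $\Sym^\alpha\Sigma$ for the space of configurations of multidegree $\alpha$ in $\Sigma$.

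Let $\mathcal K_\psi$ be the Kummer sheaf with trace function $\psi$ on the $k$-torus of units of $R$. On the open set $\mathcal U_\alpha\subset\mathcal X_\alpha$ where $mn$ and $NF$ are coprime, pull it back by $\Res(F,m)/\Res(F,n)$. Let $K_\alpha$ be the intersection complex on $\mathcal X_\alpha$ of this local system, normalized to lie in degree $0$ on $\mathcal U_\alpha$. It is pure of weight $0$ \cite{BBD}. Let $a(\ff)$ be the trace of Frobenius on its stalk at $\ff$. Then
\begin{equation}\label{a-good}
a(m,n,F)=\chi_F(m)\overline{\chi_F}(n)\qquad\text{if }(mn,NF)=1 .
\end{equation}

Multiplication $\mathcal X_\alpha\times\mathcal X_\beta\to\mathcal X_{\alpha+\beta}$ is \'etale on the open set of pairs of disjoint configurations. On that set, $K_{\alpha+\beta}$ pulls back to $K_\alpha\boxtimes K_\beta$ tensored with the Kummer local system whose trace function is $\langle\cdot,\cdot\rangle$. Indeed, this holds over $\mathcal U_{\alpha+\beta}$ by multiplicativity of resultants, and intermediate extension commutes with \'etale pullback, external products and tensoring by local systems. We refer to this property as \emph{factorization}. It gives, as in \cite{Sa},
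\begin{equation}\label{a-mult}
a(\ff\bg)=a(\ff)\,a(\bg)\,\langle\ff,\bg\rangle\qquad\text{if }(N\ff,N\bg)=1 .
\end{equation}

Over $\C$, the monodromy of $K_\alpha$ when a point of colour $a$ goes round a point of colour $b\neq a$ is $\mathsf q_{ab}\mathsf q_{ba}$, and exchanging two neighbouring points of the same colour acts trivially. We need the following result, which is stated in \cite[\S\S2--3]{KS} in its Verdier dual form.

\begin{prop}[Kapranov--Schechtman]\label{prop-KS}
The group $H^i_c(\Sym^\beta\R,K_\beta)$ vanishes for $i\neq|\beta|$, and its dual is $\B_\beta$ for $i=|\beta|$. The boundary map obtained by letting two horizontal lines come together is the multiplication of $\B$.
\end{prop}

Other conventions replace $\B$ by a cocycle twist, or exchange the letters $0$ and $2$. Neither affects the bounds of Lemmas \ref{lem-growth} and \ref{lem-tor}.

As in \cite{KS}, stratify $\Sym^\alpha\C$ by the ordered list $(\beta_1,\dots,\beta_j)$ of the multidegrees on the occupied horizontal lines. A stratum is homeomorphic to $\R^j\times\prod\Sym^{\beta_i}\R$. Its compactly supported cohomology lies in degree $|\alpha|+j$ and is dual to $\B_{\beta_1}\otimes\dots\otimes\B_{\beta_j}$. The spectral sequence of the stratification reduces to the dual of the bar complex, so
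\begin{equation}\label{plane}
\dim H_c^{|\alpha|+j}(\Sym^\alpha\C,K_\alpha)=\dim\Tor_j^\B(\C,\C)_\alpha .
\end{equation}

We also need a variant. Let $\mathcal Y_\alpha$ be the space of configurations in the strip $0\leq\operatorname{Im}z\leq1$ which have only odd colours on the lower edge and only even colours on the upper edge. Stratify it in the same way. The strata with $j$ occupied interior lines give $\Lambda_1\otimes\B_+^{\otimes j}\otimes\Lambda_0$, where $\B_+$ is the augmentation ideal. When an interior line moves onto an edge, the boundary map is again multiplication if the line carries only colours allowed on that edge. Otherwise the limit lies outside $\mathcal Y_\alpha$, and the boundary map is zero. We obtain the two-sided bar complex, so for all $j\in\Z$,
\begin{equation}\label{strip}
\dim H_c^{|\alpha|+j}(\mathcal Y_\alpha,K_\alpha)=\dim\Tor_j^\B(\Lambda_1,\Lambda_0)_\alpha .
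\end{equation}

\subsection{Upper bounds for Betti numbers}\label{sec-betti}

We work over $\overline k$ or over $\C$. Let $S$ be a finite subset of the affine line which contains $0$ and $1$. Let $\mathcal X^\circ_\alpha$ be the space of configurations which avoid $S$. Let $\mathcal X'_\alpha\supset\mathcal X_\alpha^\circ$ be the open set in which, in addition, odd colours may occupy the point $0$ and even colours may occupy the point $1$. Let $\Theta$ be any tensor product of cubic Kummer sheaves in the functions $f_a(s)$, for $s\in S$, on $\mathcal X_\alpha^\circ$. With $\iota:\mathcal X^\circ_\alpha\to\mathcal X'_\alpha$ the inclusion, put
\[
K'_\alpha=R\iota_*(K_\alpha\otimes\Theta).
\]

\begin{lem}\label{lem-compare}
The stalks of $K_\alpha$ and the groups $H^i_c(\mathcal X'_\alpha,K'_\alpha)$ have the same dimensions over $\overline k$ as over $\C$, for a suitable subset of $\C$ with $|S|$ elements.
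\end{lem}

\begin{proof}
This is the usual specialization argument for tame sheaves. Lift $S$ to the ring $W$ of Witt vectors of $\overline k$, and embed $W$ in $\C$. We may order the roots, and take invariants under the symmetric groups at the end. All our complexes then live on open subsets of $\mathbb A_W^{|\alpha|}$, stratified by the hyperplanes $z_i=z_j$ and $z_i=s$. These hyperplanes have the same intersection pattern in both fibres, and the Kummer sheaves extend over $W$.

Consider the complexes whose cohomology sheaves are lisse on all strata. These sheaves are tame, by Abhyankar's lemma. Blowing up the intersections of the hyperplanes, including the one at infinity, makes any stratum the complement of a divisor with normal crossings relative to $W$. Each piece of that divisor which lies over a smaller stratum is the product of the latter with complements of hyperplane arrangements. By \cite[Th.\ finitude, Appendice]{SGA} and proper base change, direct images from strata stay in this class of complexes and commute with passage to the fibres. Also, every complex in the class has lisse compactly supported cohomology over $W$. The intermediate extension is built from such direct images and from truncations \cite[2.1.11]{BBD}. The lemma now follows from the comparison of \'etale and singular cohomology.
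\end{proof}

\begin{prop}\label{prop-betti}
For $t\geq1$ and $0<y<1$,
\[
\sum_{\alpha,i}\dim H_c^i(\mathcal X'_\alpha,K'_\alpha)\,t^{i-|\alpha|}y^{|\alpha|}\leq\frac{H(y)^{|S|}\,\mathcal T(t,y)}{(1-y)^4}.
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem-compare} we may work over $\C$. Choose disjoint parallel rays from the points of $S$ to infinity. Let $\Delta_0,\Delta_1$ be the open discs of radius $r$ about $0$ and $1$. We take $r$ so small that the closed discs of radius $2r$ are disjoint and that each meets only its own ray. We will use that a half-open interval has no compactly supported cohomology.

\emph{Step 1.} Consider the closed subset of $\mathcal X'_\alpha$ where some point of even colour lies in $\overline{\Delta_0}$. Let $\rho\in(0,r]$ be the least distance from such a point to $0$. Take radial homeomorphisms of $\C$, piecewise linear in $|z|$ and supported in $|z|\leq2r$, which send the circle of radius $r$ to the circle of radius $\rho$. They identify our subset with $(0,r]\times\{\rho=r\}$. Along each interval the pattern of coincidences does not change, so the cohomology sheaves of $K'_\alpha$ are constant there. Hence this subset has no compactly supported cohomology, and we may delete it. In the same way we delete the configurations with a point of odd colour in $\overline{\Delta_1}$.

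\emph{Step 2.} Stratify what remains by the multidegree $\beta$ of the points in $\Delta_0$. All these points have odd colour, so $K_\beta$ is the constant sheaf. Suppose that $\beta\neq0$, and consider the map which forgets these points. Its fibres are $\Sym^\beta\Delta_0$. By factorization, the restriction of $K'_\alpha$ to a fibre is a constant complex tensored with the derived direct image of a Kummer local system on $\Sym^\beta(\Delta_0\setminus\{0\})$. The compactly supported cohomology of that direct image is a direct summand of a tensor product of $|\beta|$ complexes of the form
\[
R\Gamma_c(\Delta_0,R\iota_*\mathcal K)=R\Gamma_c\big([0,r)\times\R/2\pi\Z,\ \mathcal K\big)=0,
\]
where $\mathcal K$ is a local system on the punctured disc. So we may delete the strata with $\beta\neq0$. We do the same for $\Delta_1$.

We are left with $K_\alpha\otimes\Theta$ on the space of configurations which avoid $S\cup\Delta_0\cup\Delta_1$, have only odd colours on $\partial\Delta_0$, and have only even colours on $\partial\Delta_1$.

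\emph{Step 3.} The complement of $S\cup\Delta_0\cup\Delta_1$ is the disjoint union of $|S|$ open rays, the two points where the rays from $0$ and $1$ leave the discs, and a surface $\Sigma$. The surface $\Sigma$ is simply connected, and its boundary consists of two open arcs. An orientation-preserving homeomorphism, defined on a neighbourhood of $\Sigma$, takes it onto the strip $0\leq\operatorname{Im}z\leq1$. This identifies the allowed configurations in $\Sigma$ with the spaces $\mathcal Y_\beta$, and it preserves the intersection complexes.

Stratify by the multidegrees in all these pieces. Each stratum is a product. If $z$ and $z'$ range over two different pieces, or if $z'\in S$, then $\log(z-z')$ has a continuous branch. So the Kummer local systems which come from $\Theta$ and from factorization are trivial on the stratum, and our complex is the external product of the complexes $K_\beta$ of the pieces.

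The dimension of $H^i_c$ is at most the sum of its dimensions over the strata, and we evaluate this sum by the K\"unneth formula. Each ray contributes a factor at most $H(y)$, by Proposition \ref{prop-KS} and Lemma \ref{lem-growth}. Each of the two points carries two colours and a stalk $\C$ in degree $0$, so it contributes $(1-y/t)^{-2}\leq(1-y)^{-2}$. The surface $\Sigma$ contributes $\mathcal T(t,y)$, by \eqref{strip}.
\end{proof}

\subsection{Upper bounds for the corrected series}

We begin with the coefficients at prime powers.

\begin{lem}\label{lem-local}
If $N\ff=P^r$ with $r\geq1$, then $|a(\ff)|\leq b_r|P|^{(r-1)/2}$. If $r=2$, then $|a(\ff)|\leq1$.
\end{lem}

\begin{proof}
By factorization, the stalk at $\ff$ is a tensor product indexed by the roots of $P$, up to a twist of finite order. Each factor is the stalk of some $K_\beta$, with $|\beta|=r$, at a configuration concentrated in one point. Frobenius permutes the factors cyclically. So, up to a root of unity, $a(\ff)$ is the trace of the $(\deg P)$-th power of Frobenius on a single factor.

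By the support condition for intersection complexes, this factor lies in degrees $0\leq i\leq r-1$. By purity, the eigenvalues in degree $i$ have absolute value at most $|P|^{i/2}$. Over $\C$, the cohomology sheaves of $K_\beta$ are constant along the orbits of the positive dilations. So the stalk at the origin is $H^*(\Sym^\beta\C,K_\beta)$. The Verdier dual of $K_\beta$ is, up to a shift, the same complex with the colours $0$ and $2$ exchanged. By \eqref{plane} and Lemma \ref{lem-compare}, the factor therefore has total dimension at most $b_r$.

If $r=2$, then either \eqref{a-good} applies, or $P$ divides each of $mn$ and $NF$ exactly once. In the second case, the configuration lies on a smooth divisor around which the monodromy is non-trivial, and the stalk vanishes.
\end{proof}

We now define the corrected series
\[
Z_\hh^\sharp(x)=\sum_\ff a(\ff)\,\langle\hh,\ff\rangle\,x^\ff .
\]

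\begin{prop}\label{prop-23}
For $\sigma>2/3$ we have $\|\Pi Z^\sharp_\hh\|_\sigma\ll|D_\hh|^\kappa$.
\end{prop}

\begin{proof}
Let $\mathbf t=(T^2-T,T^2-T,1)$. By \eqref{a-mult},
\[
Z^\sharp_\hh=\sum_{D_\bg\mid T^2-T}a(\bg)\,\langle\hh,\bg\rangle\,x^\bg\,Z^\sharp_{\hh\bg\mathbf t}.
\]
The sum of $|a(\bg)|\,|N\bg|^{-\sigma}$ over these $\bg$ converges, by Lemmas \ref{lem-local} and \ref{lem-tor}. So we may assume that $T^2-T$ divides $D_\hh$.

Write $\hh=(m',n',F')$. We apply Section \ref{sec-betti} with $S$ the set of roots of $D_\hh$, and with $\Theta$ the pullback of $\mathcal K_\psi$ by
\[
(m,n,F)\longmapsto\frac{\Res(F',m)\Res(F,m')}{\Res(F',n)\Res(F,n')}.
\]
Everything is then defined over $k$, and $\Theta$ has trace function $\langle\hh,\cdot\rangle$. Let $Z'_\hh$ be the series whose coefficient of $x^\alpha$ is the sum of the traces of Frobenius on $K'_\alpha$ over $\mathcal X'_\alpha(k)$.

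Geometrically, $\mathcal X'_\alpha\setminus\mathcal X^\circ_\alpha$ consists of the four transversal hyperplanes $F_1(0)=0$, $F_2(0)=0$, $m(1)=0$ and $n(1)=0$. Only colours of one parity can meet at $0$, and the same holds at $1$. So, by factorization, a stalk of $K'_\alpha$ is the tensor product of the stalks of $K_\alpha$ and of $R\iota_*\Theta$. The latter vanishes if $\Theta$ is ramified along a hyperplane through the point. Otherwise it is the stalk of the extension of $\Theta$, tensored with an exterior algebra on one copy of $\overline\Q_\ell(-1)$, in degree $1$, for each such hyperplane.

In particular $K'_\alpha$ has weights at most $4$. By the trace formula and Deligne's theorem \cite{De}, the coefficient of $x^\alpha$ in $Z'_\hh$ is at most $\sum_iq^{(i+4)/2}\dim H^i_c(\mathcal X'_\alpha,K'_\alpha)$ in absolute value. We apply Proposition \ref{prop-betti} with $t=q^{1/2}$ and $y=q^{1/2-\sigma}<q^{-1/6}$. Then $ty^3<1$, so Lemmas \ref{lem-growth} and \ref{lem-tor} give
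\begin{equation}\label{Zprime}
\|Z'_\hh\|_\sigma\ll H(q^{-1/6})^{\deg D_\hh}\leq|D_\hh|^\kappa .
\end{equation}

It remains to recover $Z^\sharp_\hh$. Let $J$ consist of the triples $(T-1,1,1)$, $(1,T-1,1)$ and $(1,1,\varpi)$, where $\varpi$ runs over the primes of $\M_R$ above $T$. Then
\[
\Pi=\prod_{\pp\in J}\big(1-(|N\pp|\,x^\pp)^3\big).
\]
The elements of $J$ correspond to the Frobenius orbits on the four hyperplanes. Let $J_\hh\subset J$ be the subset along which $\Theta$ is unramified. It contains the triples $(1,1,\varpi)$ exactly when the multiplicities of $T$ in $m'$ and $n'$ agree modulo $3$. It contains the other two exactly when the multiplicities of $T-1$ in $F'_1$ and $F'_2$ agree modulo $3$. The extension of $\Theta$ is obtained by deleting those powers of $T$, or of $T-1$, from $\hh$. So its trace function $\theta$ is completely multiplicative.

By the description of the stalks, each $\pp\in J_\hh$ which divides a triple multiplies its trace by $1-|N\pp|$. Also $a(\bg)=1$ for every product $\bg$ of elements of $J$, by \eqref{a-good} and because $\chi_\varpi(T-1)=1$. Using \eqref{a-mult} and summing the geometric series over the powers of each $\pp$, we find
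\begin{equation}\label{Zprime-formula}
Z'_\hh=\sum_\ff a(\ff)\,\langle\hh,\ff\rangle\,x^\ff\prod_{\pp\in J_\hh}\frac{1-|N\pp|\,\theta(\pp)\langle\pp,\ff\rangle x^\pp}{1-\theta(\pp)\langle\pp,\ff\rangle x^\pp}.
\end{equation}

Now replace $\hh$ by $\hh\prod_{\pp\in J}\pp^{j_\pp}$, with $0\leq j_\pp\leq2$. This changes neither $D_\hh$ nor $J_\hh$. It does not change the values $\theta(\pp)$ either, again because $\chi_\varpi(T-1)=1$. It multiplies $\langle\hh,\ff\rangle$ by $\prod\langle\pp,\ff\rangle^{j_\pp}$. By orthogonality, the bound \eqref{Zprime} therefore also holds for the part of the sum \eqref{Zprime-formula} in which all the $\langle\pp,\ff\rangle$ take prescribed values. On such a part, the product over $J_\hh$ is a fixed rational function whose numerator divides $\Pi$. We multiply by the polynomial obtained by dividing $\Pi$ by this function, and add the at most $81$ parts.
\end{proof}

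\subsection{Proof of Proposition \ref{prop-main}}

Say that $P$ is \emph{bad} for $\ff=(m,n,F)$ if $P\mid NF$ and $P^2\mid N\ff$. The triples without bad primes are those with $NF$ square-free and coprime to $mn$. By \eqref{a-good}, $Z_\hh$ is the part of $Z_\hh^\sharp$ over these triples. Let $\mathcal G$ be the set of triples $\bg$, including the trivial one, for which every prime dividing $N\bg$ is bad. Then
\begin{align}
Z^\sharp_\hh&=\sum_{\bg\in\mathcal G}a(\bg)\,\langle\hh,\bg\rangle\,x^\bg\,Z_{\hh\bg},\label{sieve1}\\
Z_\hh&=\sum_{\bg\in\mathcal G}\mu(D_\bg)\,a(\bg)\,\langle\hh,\bg\rangle\,x^\bg\,Z^\sharp_{\hh\bg}.\label{sieve2}
\end{align}
The first identity follows from \eqref{a-mult} by splitting off the bad primes of $\ff$. On the right of the second, the term $a(\ff)\langle\hh,\ff\rangle x^\ff$ occurs once for each subset of the bad primes of $\ff$, with the sign given by the parity of the subset.

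There are at most $(r+1)^3$ triples with $N\bg=P^r$. By Lemma \ref{lem-local},
\[
\sum_{\bg\in\mathcal G}\frac{|a(\bg)|\,|D_\bg|^\lambda}{|N\bg|^\sigma}\leq\prod_P\Big(1+27|P|^{\lambda-2\sigma}+\sum_{r\geq3}(r+1)^3b_r|P|^{\lambda+\frac{r-1}2-r\sigma}\Big).
\]
For $2/3<\sigma<1$, the factor at $P$ is $1+O(|P|^{\lambda+1-3\sigma})$ by Lemma \ref{lem-tor}. Hence
\begin{equation}\label{badsum}
\sum_{\bg\in\mathcal G}\frac{|a(\bg)|\,|D_\bg|^\lambda}{|N\bg|^\sigma}<\infty\qquad\text{if }0\leq\lambda<3\sigma-2 .
\end{equation}

We may assume that $\eps$ is small. From \eqref{sieve1}, Lemma \ref{lem-34} and \eqref{badsum} we get $\|\Pi Z^\sharp_\hh\|_{3/4+\eps}\ll|D_\hh|^\eps$. Proposition \ref{prop-23} gives $\|\Pi Z^\sharp_\hh\|_{2/3+\eps}\ll|D_\hh|^\kappa$. Since $\sigma_q=\frac23\vartheta+\frac34(1-\vartheta)$, convexity gives
\[
\|\Pi Z^\sharp_\hh\|_{\sigma_q+\eps}\ll|D_\hh|^{\vartheta\kappa+\eps}.
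\]
We insert this into \eqref{sieve2}. By \eqref{params} we have $\vartheta\kappa+\eps<3(\sigma_q+\eps)-2$, so \eqref{badsum} applies, and the proposition follows. \qed

\subsection{The proof of Theorem \ref{thm-off}}

Let $\sigma=\sigma_q+\eps$ with $\eps$ small. Separating the primes which divide $h$, we have
\[
Y:=\sum_{\ff=(m,n,F)}\mu^2(NF)\chi_F(hm)\overline{\chi_F}(n)\,x^\ff=\sum_{m',n'\mid h^\infty}x_0^{\deg m'}x_2^{\deg n'}Z_{(hm',n',1)} .
\]
Since $\vartheta\kappa<1/4$, Proposition \ref{prop-main} gives $\|\Pi Y\|_\sigma\ll|h|^{1/4}$. By Lemma \ref{lem-G}, the part of $\Pi Y$ in which $hmn^2$ is a cube has norm
\[
\ll\sum_{hmn^2\text{ a cube}}|hmn|^\eps|mn|^{-\sigma}\ll|h|^{2\eps}.
\]
So the part $V$ of $Y$ in which $hmn^2$ is not a cube satisfies $\|\Pi V\|_\sigma\ll|h|^{1/4}$.

We now remove $\Pi$. Since $\sigma<1$, both $\Pi_0$ and $\Pi_1$ are bounded below in absolute value on the torus $|x_i|=q^{-\sigma}$. Let $V_{d_1,d_2}(x_0,x_2)$ be the coefficient of $x_1^{d_1}x_3^{d_2}$ in $V$. By Lemma \ref{lem-G}, the coefficient of each $x_0^ax_2^b$ in $\Pi_0V$ is holomorphic for $|x_1|,|x_3|<q^{-1/2}$. We apply Cauchy's formula to it on $|x_1|=|x_3|=q^{-\sigma}$, and sum over $a$ and $b$. This gives
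\[
\|\Pi_0V_{d_1,d_2}\|_\sigma\ll q^{\sigma(d_1+d_2)}\|\Pi V\|_\sigma .
\]
If $d_1+d_2>0$, then $V_{d_1,d_2}$ is holomorphic for $|x_0|,|x_2|<q^{-1/2}$. Indeed, it is a finite linear combination of the polynomials $\mathcal L(x_0,\chi_F)\mathcal L(x_2,\overline{\chi_F})$, minus the terms in which $hmn^2$ is a cube, and these converge there. By Cauchy's formula again, its coefficient of $x_0^ax_2^b$ is $\ll|h|^{1/4}q^{\sigma(a+b+d_1+d_2)}$. Summing over the at most $g+2$ pairs $(d_1,d_2)$ in \eqref{degrees} proves the theorem. \qed

\section{The non-Kummer setting}

\subsection{Setup}

This subsection applies in both settings. Let $\sigma=\sigma_q+\eps$. By Theorem \ref{thm-off} with $h=1$, for $|u|=q^{-\sigma}$ we have
\begin{equation}\label{diag}
\sum_{\chi\in\mathcal F_g}\mathcal L(u,\chi)\mathcal L(u,\overline\chi)=M_g(u)+O(q^{\sigma g}),\qquad
M_g(u)=\sum_{\chi_F\in\mathcal F_g}\ \sum_{\substack{mn^2\text{ a cube}\\(mn,NF)=1}}u^{\deg mn}.
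\end{equation}
With $U=u^{\deg P}$, the inner sum has the Euler factor
\[
w_P(u)=\sum_{\substack{i,j\geq0\\ 3\mid i-j}}U^{i+j}=\frac{1+U^3}{(1-U^2)(1-U^3)}
\]
at each $P\nmid NF$. Therefore
\begin{equation}\label{Mg}
M_g(u)=\frac{\mathcal C(u)}{1-qu^2}\sum_{\chi_F\in\mathcal F_g}\ \prod_{P\mid NF}w_P(u)^{-1},\qquad\mathcal C(u)=\frac{1-qu^6}{(1-qu^3)^2}.
\end{equation}

\subsection{The main term}

Now let $q\equiv2\pmod3$ and let $g$ be even. The conductors are products of primes of even degree, and each such prime carries two characters. So the sum over $F$ in \eqref{Mg} is the coefficient of $z^{g+2}$ in
\[
\prod_{2\mid\deg P}\Big(1+\frac{2z^{\deg P}}{w_P(u)}\Big)=\frac{\mathcal A_\nK(u,z)}{1-q^2z^2},
\]
where
\[
\mathcal A_\nK(u,z)=\prod_{2\nmid\deg P}(1-z^{2\deg P})\prod_{2\mid\deg P}(1-z^{\deg P})^2\Big(1+\frac{2z^{\deg P}}{w_P(u)}\Big).
\]
This product is even in $z$, and it converges absolutely in the region
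\begin{equation}\label{region}
|u|<1,\qquad|z|<q^{-1/2},\qquad|zu^2|<q^{-1}.
\end{equation}
We move the contour to $|z|=q^{-\sigma}$, crossing the poles at $z=\pm1/q$. Together with \eqref{numerator} and \eqref{diag}, this gives, for $|u|=q^{-\sigma}$,
\begin{equation}\label{avg-nK}
\sum_{\chi\in\mathcal F_g}\mathcal P_\chi(u)=q^{g+2}\,\frac{\mathcal E_\nK(u)}{1-qu^2}+O(q^{\sigma g}),\qquad\mathcal E_\nK(u)=\frac{\mathcal C(u)\,\mathcal A_\nK(u,1/q)}{(1-u)^2}.
\end{equation}
The function $\mathcal E_\nK$ is holomorphic for $|u|<q^{-1/3}$, and it is positive at $u=\pm q^{-1/2}$.

\subsection{The proof of Theorem \ref{thm-nK} and Corollary \ref{cor-middle}}\label{sec-proof-nK}

Insert \eqref{avg-nK} into \eqref{afe} with $r=q^{-\sigma}$. The error term contributes $O(q^{(2\sigma-1/2)g})$, and $2\sigma-1/2=1-\delta_q+2\eps$. The main term contributes
\[
\frac{q^{g+2}}{2\pi i}\oint_{|u|=q^{-\sigma}}\frac{\mathcal E_\nK(u)}{(1-\sqrt q\,u)^2(\sqrt q\,u)^g}\,\frac{du}u .
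\]
We move the contour to $|u|=q^{-1/3-\eps}$, crossing the double pole at $u=q^{-1/2}$, and obtain
\[
q^{g+2}\Big((g+1)\,\mathcal E_\nK(q^{-1/2})-q^{-1/2}\mathcal E_\nK'(q^{-1/2})\Big)+O\big(q^{(5/6+\eps)g}\big).
\]
Now $|L(1/2,\chi)|^2=(1-q^{-1/2})^2\,\mathcal P_\chi(q^{-1/2})$ and $\delta_q<1/6$. This proves Theorem \ref{thm-nK}, with
\begin{equation}\label{const-nK}
C_{\nK,1}=\frac{\zeta_q(3/2)^2}{\zeta_q(3)}\,\mathcal A_\nK(q^{-1/2},q^{-1}),\qquad
C_{\nK,2}=C_{\nK,1}\Big(1-q^{-1/2}\,\frac{\mathcal E_\nK'}{\mathcal E_\nK}(q^{-1/2})\Big).
\end{equation}

For Corollary \ref{cor-middle}, we integrate \eqref{avg-nK} against $(\sqrt q\,u)^{-g}\,du/u$ instead. The error terms are the same. There are now simple poles at $u=\pm q^{-1/2}$, and they give
\[
C_{\nK,3}=\tfrac12\big(\mathcal E_\nK(q^{-1/2})+\mathcal E_\nK(-q^{-1/2})\big)>0 .
\]
This finishes the proof. \qed

\section{The Kummer setting}

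\subsection{The main term}

Let $q\equiv1\pmod3$. We start again from \eqref{diag} and \eqref{Mg}. The generating series of the sum over $F$, with $z_i$ marking the degree of $F_i$, is
\[
\prod_P\Big(1+\frac{z_1^{\deg P}+z_2^{\deg P}}{w_P(u)}\Big)=\frac{\mathcal A_\K(u,z_1,z_2)}{(1-qz_1)(1-qz_2)},
\]
where
\[
\mathcal A_\K(u,z_1,z_2)=\prod_P(1-z_1^{\deg P})(1-z_2^{\deg P})\Big(1+\frac{z_1^{\deg P}+z_2^{\deg P}}{w_P(u)}\Big).
\]
This product is symmetric in $z_1$ and $z_2$, and it converges absolutely when both satisfy \eqref{region}. We detect the congruence in \eqref{degrees} with cube roots of unity. The sum over $F$ in \eqref{Mg} is then
\[
\frac13\sum_{\xi^3=1}\frac{\overline\xi}{2\pi i}\oint\frac{\mathcal A_\K(u,\xi z,\overline\xi z)}{(1-q\xi z)(1-q\overline\xi z)}\,\frac{dz}{z^{g+2}},
\]
where the integral is over a small circle. We move the contour to $|z|=q^{-\sigma}$. For $\xi=1$ there is a double pole at $z=1/q$. For $\xi\neq1$ there are simple poles at $z=\xi/q$ and $z=\overline\xi/q$. We collect their residues using the symmetry of $\mathcal A_\K$ and the relation $\omega+\overline\omega=-1$. For $|u|=q^{-\sigma}$ this gives
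\begin{equation}\label{avg-K}
\sum_{\chi\in\mathcal F_g}\mathcal P_\chi(u)=q^{g+1}\,\frac{g\,\mathcal E_{\K,1}(u)+\mathcal E_{\K,2}(u)}{1-qu^2}+O(q^{\sigma g}),
\end{equation}
where
\begin{align*}
\mathcal E_{\K,1}(u)&=\frac{\mathcal C(u)}3\,\mathcal A_\K\big(u,\tfrac1q,\tfrac1q\big),\\
\mathcal E_{\K,2}(u)&=\frac{\mathcal C(u)}3\Big[2\mathcal A_\K\big(u,\tfrac1q,\tfrac1q\big)-\frac1q\,\frac d{dz}\mathcal A_\K(u,z,z)\Big|_{z=1/q}-\sum_{\xi\in\{\omega,\overline\omega\}}\frac{\xi^{g+1}}{1-\xi}\,\mathcal A_\K\big(u,\tfrac1q,\tfrac\xi q\big)\Big].
\end{align*}
Both functions are holomorphic for $|u|<q^{-1/3}$, and the second depends on $g$ only modulo $3$.

\subsection{The proof of Theorem \ref{thm-K}}

Here $|L(1/2,\chi)|^2=\mathcal P_\chi(q^{-1/2})$. We insert \eqref{avg-K} into \eqref{afe} and move the contour as in Section \ref{sec-proof-nK}. The error term is $O(q^{(1-\delta_q+2\eps)g})$. The double pole at $u_0=q^{-1/2}$ gives $q^{g+1}(C_{\K,1}g^2+C_{\K,2}g+C_{\K,3})$, where
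\begin{equation}\label{const-K}
\begin{aligned}
C_{\K,1}&=\mathcal E_{\K,1}(u_0)=\frac{\zeta_q(3/2)^2}{3\zeta_q(3)}\,\mathcal A_\K(q^{-1/2},q^{-1},q^{-1})>0,\\
C_{\K,2}&=\mathcal E_{\K,1}(u_0)-u_0\,\mathcal E_{\K,1}'(u_0)+\mathcal E_{\K,2}(u_0),\\
C_{\K,3}&=\mathcal E_{\K,2}(u_0)-u_0\,\mathcal E_{\K,2}'(u_0).
\end{aligned}
\end{equation}
This finishes the proof. \qed

\end{document}
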